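# Duality Based Algorithms Below Ratio 2 for Weighted Interval Selection and Convex Recoloring

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic polynomial-time 1.9995-approximation algorithm for the weighted job interval selection problem. The same ratio follows for weighted non-preemptive throughput maximization on any number of unrelated machines. Ratio 2 has been known since 2000 and, to our knowledge, has been improved for general intervals only in the unweighted case. Our analysis uses a linear program whose variables are compatible sets of intervals. The algorithm places dual prices on parts of the time axis, and a heavy interval pays for the parts it spans. We also apply dual prices to a minimization variant on trees, convex recoloring, and improve its approximation ratio from $2+\varepsilon$ to $3/2$.

**Keywords:** Interval selection, throughput maximization, convex recoloring, linear programming duality, approximation algorithm.

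**MSC:** 68W25, 90C27, 90B35.

## 1 Introduction

A machine that is asked for more work than it can do must decide which requests to serve. In a basic model of this situation, every job comes with a list of time intervals in which it could run, and every interval has a weight. We must choose pairwise disjoint intervals, at most one per job, of maximum total weight. This is the *weighted job interval selection problem* (WJISP). It also captures *weighted throughput maximization*, where a job has a release time, a deadline and a processing time on each of several machines, and must run without interruption.

Spieksma [15] showed that interval selection is APX-hard even with unit weights, and that in this case a greedy algorithm has ratio 2. Bar-Noy, Guha, Naor and Schieber [3] studied the weighted problem by LP rounding. Berman and DasGupta [6] and Bar-Noy et al. [2] gave combinatorial 2-approximations for WJISP, and $(2+\varepsilon)$-approximations for weighted throughput maximization.

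For unit weights, Chuzhoy, Ostrovsky and Rabani [8] improved the ratio to $e/(e-1)+\varepsilon$. For unit weights and time windows on identical machines, it was further improved to about 1.551 by Im, Li and Moseley [11], and to $4/3+\varepsilon$ by Armbruster et al. [1]. As far as we know, it has remained open whether any ratio below 2 is possible for arbitrary weights.

We answer this question affirmatively, with ratio 1.9995 for both weighted problems (Theorems 9 and 13). The improvement is small, and the degree of the polynomial running time is very large. We have not tried to optimize either.

The natural linear program has one constraint per job and one per point in time, and its integrality gap is 2 [15]. To see this, let one job have a single long interval, and let a second job have $t$ disjoint intervals inside it, all of weight 1. The values $1-1/t$ on the long interval and $1/t$ on each short one are feasible, although only one job can be served. With unit weights, one can cut time into short blocks and discard the intervals that cross a cut [8]. With general weights, the crossing intervals may carry half of the value, and they may be nested to unbounded depth.

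Our approach has parallels with the analysis of maximum agreement forests by Olver, Schalekamp, van der Ster, Stougie and van Zuylen [14], whose formulation was later also used for exact computation [10]. They replace constraints on small obstructions by variables for entire *compatible sets*, and they charge a set for every node that it spans. They then certify their solution with dual values built up from the bottom of a tree.

In our relaxation, the compatible sets of light intervals in a window share one unit of capacity with the heavier intervals that span the window. We compute prices from the lightest intervals upwards, and choose intervals in the opposite order. Unlike in [14], the relaxation is actually solved.

These prices give a ratio below 2 unless almost all of their value lies deep underneath heavier intervals. In that case we use a second, quadratic system of prices. It exploits the fact that the relaxation does not let one heavy interval hide all the options of a light job.

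Several ingredients are borrowed. Blocks with a configuration LP come from [8]. Residual weights followed by a reverse pass come from [2, 6]. Sampling configurations independently is standard for assignment problems [9].

We also consider *convex recoloring*, introduced by Moran and Snir [13] to measure how far a character is from fitting a phylogenetic tree. Here colors play the role of jobs and subtrees the role of intervals, and the objective is to minimize the weight that is lost. The best ratios that we know of are 2 for paths [12] and $2+\varepsilon$ for trees [4], with better ratios when each color occurs at most twice [5]. We obtain ratio $3/2$ on all trees, by a short combinatorial algorithm that constructs a dual solution in the manner of [14] (Theorem 10).

**Outline.** Section 2 fixes notation and reduces the problem to instances with well-separated weights. Section 3 describes the algorithm, and Section 4 proves its guarantee. Section 5 treats convex recoloring. The appendices cover the running time and the extension to time windows.

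## 2 Preliminaries

An instance consists of a set $\mathcal I$ of $n$ nonempty half-open intervals $[s,e)$. Each $I\in\mathcal I$ has a rational weight $w_I>0$ and belongs to a job $j(I)$. Distinct members of $\mathcal I$ may have the same endpoints.

**Definition 1.** Two intervals *conflict* if they intersect or belong to the same job. A set of intervals is *compatible* if no two of its members conflict.

We write OPT for the maximum weight of a compatible set. For a vector $x\ge0$ indexed by $\mathcal I$, the *mass* of $A\subseteq\mathcal I$ is $x(A)=\sum_{I\in A}x_I$. The *load* at a point is the mass of the intervals containing it. We write $a^+=\max(a,0)$.

The first lemma is the argument of [2, 6], stated for an arbitrary load.

**Lemma 1.** *Suppose that $x$ has load at most $\lambda$ everywhere and gives every job mass at most 1. For any weights $c\in\mathbb Q^{\mathcal I}$, one can find in polynomial time a compatible set $S$ in the support of $x$ with $c(S)\ge c\cdot x/(1+\lambda)$.*

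*Proof.* Order the support by right endpoints. Let $N(I)$ be the set of earlier intervals that conflict with $I$, and define $a_I=(c_I-a(N(I)))^+$ in this order. Then scan in reverse, and take $I$ if $a_I>0$ and $I$ conflicts with nothing taken so far.

A taken interval has $c_I=a_I+a(N(I))$. Every $J$ with $a_J>0$ is taken or lies in $N(I)$ for a taken $I$. Hence $c(S)\ge\sum_Ja_J$.

The later intervals that intersect $J$ all contain a point just left of its right endpoint. So $J$ and the later intervals conflicting with it have mass at most $1+\lambda$. Therefore
$$c\cdot x\le\sum_Ix_I\bigl(a_I+a(N(I))\bigr)\le(1+\lambda)\sum_Ja_J.\qquad\square$$

Throughout, we use the constants
$$\varepsilon=10^{-6},\qquad \eta=1/80,\qquad K=\varepsilon^{-3/\varepsilon},\qquad k=2K/\varepsilon^2 .$$

**Definition 2.** An instance is *layered* if its intervals are partitioned into *levels* $1,\dots,L$ such that

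- all intervals of a job are in the same level;
- two weights in the same level differ by a factor of at most $K$;
- every weight in level $\ell+1$ is at most $\varepsilon^3$ times every weight in level $\ell$.

We call level $h$ *heavier* than level $\ell$, and $\ell$ *lighter* than $h$, if $h<\ell$. The same words apply to anything that belongs to these levels.

**Lemma 2.** *If weight $\alpha\,\mathrm{OPT}$ can be achieved in polynomial time on layered instances, then weight $(1-2\varepsilon)\alpha\,\mathrm{OPT}$ can be achieved on all instances.*

*Proof.* Put $I$ in class $i$ if $\varepsilon^{-3i}\le w_I<\varepsilon^{-3(i+1)}$. For each residue modulo $1/\varepsilon$, try deleting the classes with that residue. Some choice keeps weight $(1-\varepsilon)\mathrm{OPT}$ of an optimal solution.

The nonempty stretches between deleted classes become the levels. Split every job into one job per level. The result is layered, and splitting does not decrease the optimum.

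Given a solution of the layered instance, keep only the heaviest interval of each original job. The other intervals of that job weigh at most $\varepsilon^3+\varepsilon^6+\dots\le\varepsilon$ times as much. Finally, $(1-\varepsilon)/(1+\varepsilon)\ge1-2\varepsilon$. $\square$

In Sections 3 and 4 the instance is layered.

## 3 The Two-Price Algorithm

The algorithm solves a linear program and uses the solution to divide time into blocks. It then builds two compatible sets.

> **Two-Price Algorithm**
>
> 1. $(x,y)\leftarrow$ Solve-LP.
> 2. Make-Blocks.
> 3. Run Price-Blocks and Price-Windows, and return the heavier of their outputs.

The last two procedures are described with random choices, which are removed in Appendix A.

### 3.1 Solve-LP

A *window* is a nonempty half-open interval whose endpoints are endpoints of members of $\mathcal I$. For a level $\ell$ and a window $W$, we use the following notation.

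- $\mathcal I(\ell,W)$ is the set of level-$\ell$ intervals contained in $W$.
- $\mathcal C(\ell,W)$ is the family of nonempty compatible subsets of $\mathcal I(\ell,W)$ with at most $k$ members.
- $u(\ell,W)$ is the sum of $x_J$ over all $J\supseteq W$ in levels heavier than $\ell$.

There is a variable $x_I\ge 0$ for every interval, and a variable $y_{\ell,W,C}\ge0$ for every $C\in\mathcal C(\ell,W)$. We maximize $w\cdot x$ subject to
$$\sum_{I\ni t}x_I\le1\qquad\text{for all points }t,\tag{1}$$
$$\sum_{I\subseteq W,\ j(I)=j}x_I+u(\ell,W)\le1\qquad\text{for all }\ell,W\text{ and jobs }j\text{ of level }\ell,\tag{2}$$
$$\sum_{C\ni I}y_{\ell,W,C}=x_I\qquad\text{for all }\ell,W\text{ and }I\in\mathcal I(\ell,W),\tag{3}$$
$$\sum_{C}y_{\ell,W,C}+u(\ell,W)\le1+\frac{x(\mathcal I(\ell,W))}{k}\qquad\text{for all }\ell,W.\tag{4}$$
Constraint (2) for the largest window implies that every job has mass at most 1. Let LP denote the optimal value.

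**Lemma 3.** $\mathrm{LP}\ge\mathrm{OPT}$.

*Proof.* Let $x$ be the indicator vector of a compatible set $S$. Constraint (1) is clear. Fix $\ell$ and $W$.

If a heavier member of $S$ contains $W$, then $u(\ell,W)=1$ and $S$ has no member in $\mathcal I(\ell,W)$. We take all $y_{\ell,W,C}=0$.

Otherwise $u(\ell,W)=0$. Split the $m$ members of $S\cap\mathcal I(\ell,W)$ into $\lceil m/k\rceil\le1+m/k$ sets of size at most $k$, and give each of these sets the value 1. In both cases (2)–(4) hold. $\square$

From now on, $(x,y)$ is an optimal solution.

### 3.2 Make-Blocks

> **Procedure Make-Blocks.** For $\ell=1,\dots,L$:
>
> 1. Place a charge $\varepsilon x_I/K$ on the left endpoint of every level-$\ell$ interval $I$. Place a charge $x_J/\varepsilon$ on both endpoints of every heavier interval $J$.> 2. Scan the charged points from left to right. When the charge accumulated since the last new cut exceeds 1, make the current point a *cut* of level $\ell$ and reset the counter.
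> 3. Add all cuts of heavier levels, and the leftmost and rightmost endpoints of the instance.
>
> The half-open segments between consecutive cuts are the *blocks* of level $\ell$. Discard every level-$\ell$ interval that is not contained in such a block.

A lighter block that meets a heavier block is contained in it. The interior of a block carries charge at most 1. We write $B(I)$ for the block of $I$'s own level that contains $I$.

For a block $B$ of level $\ell$, put
$$q_B=1-u(\ell,B)\in[0,1],\qquad y_{B,C}=y_{\ell,B,C}.$$
These numbers refer to the LP solution before anything is discarded.

**Definition 3.** A block $B$ is *deep* if $q_B\le\eta$, and *shallow* otherwise. An interval $I$ is deep or shallow according to $B(I)$.

Let $V_d$ and $V_s$ be the sums of $w_Ix_I$ over the deep and the shallow intervals, and let $V=V_d+V_s$. Outside the proof of the next lemma, "interval" always means one that was not discarded.

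**Lemma 4.** *The blocks have the following properties.*

1. *$V\ge(1-2\varepsilon)\mathrm{LP}$.*
2. *For every block $B$, we have $\sum_Cy_{B,C}\le q_B+\varepsilon$.*
3. *The heavier intervals that meet a block $B$ without containing it have mass at most $\varepsilon$. Hence all heavier intervals that meet $B$ have mass at most $1-q_B+\varepsilon$.*
4. *A shallow interval that meets a deep block is heavier than that block.*
5. *The deep intervals have load at most $\eta$ at every point.*

*Proof.* For property 1, let $m_\ell$ be the mass of level $\ell$, let $U_\ell$ be its contribution to LP, and let $\bar w_\ell$ be its largest weight. Step 2 makes at most as many cuts as there is total charge. Apart from the two extreme points, the number of cuts of level $\ell$ is thus at most
$$\sum_{h\le\ell}\Bigl(\frac{\varepsilon}{K}m_h+\frac2\varepsilon\sum_{g<h}m_g\Bigr)\le\frac\varepsilon Km_\ell+\frac3\varepsilon\sum_{g<\ell}(\ell-g)m_g .$$
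A discarded interval has a cut in its interior. By (1), each cut loses value at most $\bar w_\ell$ in level $\ell$. We have $\bar w_\ell m_\ell\le KU_\ell$, and $\bar w_\ell m_g\le\varepsilon^{3(\ell-g)}U_g$ for $g<\ell$. So the total loss is at most
$$\Bigl(\varepsilon+\frac3\varepsilon\sum_{d\ge1}d\,\varepsilon^{3d}\Bigr)\mathrm{LP}\le2\varepsilon\,\mathrm{LP}.$$

For property 2, consider the intervals of $\mathcal I(\ell,B)$. Those that start in the interior of $B$ have mass at most $K/\varepsilon$. Those that start at its left end have mass at most 1. The total is at most $2K/\varepsilon=\varepsilon k$, and (4) applies.

Property 3 holds because an interval that meets $B$ without containing it has an endpoint in the interior of $B$.

For property 4, suppose that $J$ meets a deep block $B$ and is not heavier than $B$. Then $B(J)\subseteq B$, so $q_{B(J)}\le q_B$, and $J$ is deep.

For property 5, let $B$ be the heaviest deep block containing the point, if there is one. The heavier intervals containing $B$ have mass at least $1-\eta$, and none of them is deep. Now apply (1). $\square$

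### 3.3 Price-Blocks

The first price system records what each block is worth if it is left undisturbed. A heavier interval pays the price of every block that it meets. Put
$$\kappa_B=1+\varepsilon+(q_B-\eta)^+ .$$

> **Procedure Price-Blocks.**
>
> *Pricing pass.* For $\ell=L,\dots,1$, compute for all intervals $I$, and then for all blocks $B$, of level $\ell$:
> $$r_I=\Bigl(w_I-\sum_{B'\text{ lighter},\ B'\cap I\ne\emptyset}\pi_{B'}\Bigr)^+,\qquad \pi_B=\frac1{\kappa_B}\sum_{I:\,B(I)=B}x_Ir_I .$$
>
> *Reverse pass.* Start with $S=\emptyset$. For $\ell=1,\dots,L$:
>
> 1. Call a block of level $\ell$ *free* if it meets no member of $S$.
> 2. Independently in each free block $B$, draw one set $C$ with probability $y_{B,C}/(q_B+\varepsilon)$, and nothing with the remaining probability.
> 3. For each job, take a drawn interval with the largest $r_I$, if there is one, and add it to $S$ if $r_I>0$.
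>
> Return $S$.

Step 2 is well defined by Lemma 4(2).

### 3.4 Price-Windows

The second procedure first chooses shallow intervals, and then fills the remaining room with deep ones. Since the deep intervals have small load, their LP values can be doubled almost for free. A job therefore suffers little unless most of its deep options are covered, and the prices reflect this.

Fix a job $j$ and a threshold $\theta>0$. Let $A$ be the set of deep intervals of $j$ with weight at least $\theta$, and let $M=x(A)\le1$. For a shallow interval $J$, define
$$f_J=x(\{I\in A:B(I)\subseteq J\}),\qquad h_J=x(\{I\in A:B(I)\cap J\neq\emptyset,\ B(I)\not\subseteq J\}).$$
With $g(t)=t(2-t)$, put
$$p_J=\bigl(2-\tfrac32M\bigr)f_J+\tfrac12f_J^2+2h_J+g(M)\cdot\mathbf 1[j(J)=j].\tag{5}$$

All of these quantities depend on $(j,\theta)$. For such a quantity $Z$, write
$$\langle Z\rangle=\sum_j\int_0^\infty Z\,d\theta .$$
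The integrands are step functions, so this is a finite sum. For example, $\langle M\rangle=V_d$. Let $\beta=1/(1+2\eta)=40/41$.

> **Procedure Price-Windows.**
>
> 1. Give each shallow interval the weight $c_J=w_J-\beta\langle p_J\rangle$. Apply Lemma 1 to $c$ and the shallow part of $x$, with $\lambda=1$, to obtain $S_0$.
> 2. Form $S_1$ by keeping each member of $S_0$ with probability $1/2$, pairwise independently.
> 3. Start with $\hat x=0$. For each job with no interval in $S_1$, list its deep intervals $I$ for which $B(I)$ meets no member of $S_1$, by non-increasing weight. In this order, raise $\hat x_I$ until it reaches $2x_I$ or the job's $\hat x$-mass reaches 1.
> 4. Apply Lemma 1 to $w$ and $\hat x$, with $\lambda=2\eta$, to obtain $S_2$.
>
> Return $S_1\cup S_2$.

Step 4 is valid because $\hat x$ has load at most $2\eta$, by Lemma 4(5).

### 3.5 Correctness of the algorithm

**Lemma 5.** *Both procedures return compatible sets.*

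*Proof.* In Price-Blocks, the intervals drawn at one level come from compatible sets in disjoint blocks, and these blocks avoid all earlier choices. Each job belongs to one level, and at most one of its intervals is kept there.

In Price-Windows, the sets $S_1$ and $S_2$ are compatible by Lemma 1. No interval in the support of $\hat x$ conflicts with a member of $S_1$. $\square$

## 4 Proof of the approximation guarantee

### 4.1 The block prices

Let $\Pi$ be the sum of all prices $\pi_B$, and let $\Pi_s$ be the sum over the shallow blocks.

**Proposition 6.** *The output of Price-Blocks has expected weight at least $\Pi$. Moreover,*
$$V\le(2+2\varepsilon)\Pi-\eta\,\Pi_s\qquad\text{and}\qquad V_d\ge\Pi-\Pi_s.\tag{6}$$

*Proof.* Put $z_B=1/(q_B+\varepsilon)$. We first check that
$$1-e^{-z_B}\ge1/\kappa_B.\tag{7}$$
This is equivalent to $1/(e^{z_B}-1)\le\varepsilon+(q_B-\eta)^+$.

- If $q_B\le1/20$, then $z_B>19$, and the left side is less than $\varepsilon$.
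- If $q_B>1/20$, we use $z_B\ge0.99$, which gives $e^{z_B}-1\ge z_B+z_B^2/2+z_B^3/6\ge\frac32z_B$. The left side is then at most $\frac23(q_B+\varepsilon)\le q_B-\eta+\varepsilon$.

Now condition on the choices made before level $\ell$, and let $\mathcal F$ be the set of free blocks of this level. Fix a job of level $\ell$ and a threshold $\theta>0$. Let $M_B$ be the mass of the job's intervals $I$ with $B(I)=B$ and $r_I\ge\theta$. Then $\sum_BM_B\le1$.

A compatible set contains at most one interval of the job. By (3), the block $B\in\mathcal F$ therefore supplies one with $r_I\ge\theta$ with probability exactly $M_Bz_B$. The probability that some free block does so is at least
$$1-\exp\Bigl(-\sum_{B\in\mathcal F}M_Bz_B\Bigr)\ge\sum_{B\in\mathcal F}M_B\bigl(1-e^{-z_B}\bigr)\ge\sum_{B\in\mathcal F}\frac{M_B}{\kappa_B}.$$
The first inequality holds because $1-e^{-z}$ is concave and vanishes at 0. The second is (7).

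Integrating over $\theta$ and summing over the jobs, we find that the intervals added at level $\ell$ have expected total $r$-value at least $\sum_{B\in\mathcal F}\pi_B$.

Every $I\in S$ has $r_I>0$, so $w_I$ equals $r_I$ plus the prices of the lighter blocks that $I$ meets. Every block that was not free is met by a heavier member of $S$. Hence
$$\mathbb E\,w(S)\ge\mathbb E\Bigl[r(S)+\sum_{B\text{ not free}}\pi_B\Bigr]\ge\Pi .$$

For every interval, $w_I$ is at most $r_I$ plus the prices of the lighter blocks that $I$ meets. Multiply by $x_I$, sum over $I$, and apply Lemma 4(3):
$$V\le\sum_B\pi_B\,(\kappa_B+1-q_B+\varepsilon)=\sum_B\pi_B\bigl(2+2\varepsilon-\min(q_B,\eta)\bigr).$$
This gives the first inequality in (6). The second follows from $r_I\le w_I$ and $\kappa_B\ge1$. $\square$

So if Price-Blocks achieves only about $V/2$, then almost all of $\Pi$ lies on deep blocks, and the deep intervals carry at least about half of $V$.

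### 4.2 The window prices

The next lemma bounds what the LP solution pays at the window prices. This is where constraint (2) is needed in full.

**Lemma 7.** *For every job $j$ and threshold $\theta$,*
$$g(M)-\frac14\sum_{J\text{ shallow}}x_Jp_J\ \ge\ \Bigl(\frac{19}{24}-\frac\varepsilon2\Bigr)M .$$

*Proof.* If $M=0$, both sides vanish, so assume $M>0$. All sums over $J$ range over shallow intervals. By Lemma 4(4), only intervals heavier than $j$ can have $f_J>0$ or $h_J>0$. By (1), Lemma 4(3) and (2), respectively,
$$\sum_Jx_Jf_J\le M,\qquad\sum_Jx_Jh_J\le\varepsilon M,\qquad\sum_{J:\,j(J)=j}x_J\le1-M .$$
We claim that also
$$\sum_Jx_Jf_J^2\le M^2-\tfrac13M^3.\tag{8}$$

For $I,I'\in A$, let $W(I,I')$ be the smallest window containing $B(I)$ and $B(I')$. Let $m(I,I')$ be the mass of the members of $A$ contained in this window. An interval that contains both blocks contains $W(I,I')$. By (2), the shallow intervals that do so have mass at most $1-m(I,I')$. Expanding the square gives
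$$\sum_Jx_Jf_J^2\le\sum_{I,I'\in A}x_Ix_{I'}\bigl(1-m(I,I')\bigr).$$

Draw three members of $A$ independently, with probabilities $x_I/M$. Their blocks all belong to one level, so one of the three blocks lies weakly between the other two. By symmetry, the third block does so with probability at least $1/3$. Thus $\sum_{I,I'}x_Ix_{I'}\,m(I,I')\ge M^3/3$, which proves (8).

Substituting the four bounds into (5), we get
$$\sum_Jx_Jp_J\le\bigl(2-\tfrac32M\bigr)M+\tfrac12M^2-\tfrac16M^3+2\varepsilon M+M(2-M)(1-M)=M\bigl(4-4M+\tfrac56M^2+2\varepsilon\bigr).$$
The left side in the lemma is therefore at least $M\bigl(1-\frac5{24}M^2-\frac\varepsilon2\bigr)$, and $M\le1$. $\square$

**Proposition 8.** *The output of Price-Windows has expected weight at least*
$$\frac14V_s+\beta\Bigl(\frac{19}{24}-\frac\varepsilon2\Bigr)V_d .$$

*Proof.* Fix $(j,\theta)$, and put
$$F=\sum_{J\in S_0}f_J,\qquad X=\sum_{J\in S_1}f_J,\qquad H=\sum_{J\in S_1}h_J .$$
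The members of $S_0$ are disjoint, so $0\le X\le F\le M$. We claim that
$$\hat x(A)\ge g(M-X)-2H-g(M)\cdot\mathbf 1[S_1\text{ contains an interval of }j].\tag{9}$$

If the indicator is 1, the right side is at most 0, because $g$ is increasing on $[0,1]$. Otherwise, let $Y\ge M-X-H$ be the mass of the members of $A$ whose blocks avoid $S_1$. Step 3 treats these members before any interval of $j$ with weight below $\theta$, so $\hat x(A)=\min(1,2Y)$. Now (9) follows, since $\min(1,2t)\ge g(t)$ on $[0,1]$.

Pairwise independence gives $\mathbb EX=F/2$ and $\mathbb EX^2=\frac14F^2+\frac14\sum_{J\in S_0}f_J^2$. Using $F^2\le MF$, we obtain
$$\mathbb E\,g(M-X)=g(M)-2(1-M)\,\mathbb EX-\mathbb EX^2\ge g(M)-\bigl(1-\tfrac34M\bigr)F-\tfrac14\sum_{J\in S_0}f_J^2 .$$
Taking expectations in (9) and comparing with (5) yields
$$\mathbb E\,\hat x(A)\ge g(M)-\frac12\sum_{J\in S_0}p_J .$$

We have $w\cdot\hat x=\langle\hat x(A)\rangle$. By Lemma 1, $w(S_2)\ge\beta\,w\cdot\hat x$ and $c(S_0)\ge\frac12\sum_{J\text{ shallow}}c_Jx_J$. Therefore
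$$\begin{aligned}
\mathbb E\,w(S_1\cup S_2)&\ge\tfrac12w(S_0)+\beta\Bigl\langle g(M)-\tfrac12\sum_{J\in S_0}p_J\Bigr\rangle\\
&=\beta\langle g(M)\rangle+\tfrac12c(S_0)\\
&\ge\tfrac14V_s+\beta\Bigl\langle g(M)-\tfrac14\sum_{J\text{ shallow}}x_Jp_J\Bigr\rangle .
\end{aligned}$$
Lemma 7 and $\langle M\rangle=V_d$ complete the proof. $\square$

### 4.3 Comparing the objective values

**Theorem 9.** *There is a deterministic polynomial-time algorithm for WJISP whose output has weight at least $0.500127\cdot\mathrm{OPT}$. In particular, it is a 1.9995-approximation algorithm.*

*Proof.* Consider a nonempty layered instance. By Appendix A, both procedures can be made deterministic with the guarantees of Propositions 6 and 8. We claim that one of them achieves $0.50013\,V$.

If $\Pi\ge0.50013\,V$, then Price-Blocks does. Otherwise, (6) gives $\Pi_s\le80\bigl((2+2\varepsilon)\Pi-V\bigr)$, and so
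$$V_d\ge\Pi-\Pi_s\ge80\,V-(159+160\varepsilon)\,\Pi\ge0.479\,V .$$
Since $\beta(19/24-\varepsilon/2)\ge0.7723$, Price-Windows then achieves at least
$$\tfrac14V+0.5223\,V_d\ge0.50018\,V .$$

By Lemmas 2, 3 and 4(1), the final weight on an arbitrary instance is at least $0.50013\,(1-2\varepsilon)^2\,\mathrm{OPT}\ge0.500127\cdot\mathrm{OPT}$. Finally, $1/1.9995<0.500126$. $\square$

## 5 Convex recoloring of trees

We are given a tree $T$ on $N$ vertices. Some or all vertices have one of $m$ colors and a nonnegative weight. We must recolor $T$ so that every color class is connected, minimizing the weight of the vertices that lose their color.

Let $w_c(S)$ be the weight of the vertices of color $c$ in $S$, and let $W_c=w_c(T)$. The problem is equivalent to choosing vertex-disjoint, possibly empty subtrees $S_c$ that minimize $\sum_c(W_c-w_c(S_c))$. Indeed, uncovered vertices can be absorbed into neighboring subtrees at no cost. On a path, maximizing the retained weight is an instance of WJISP, but a guarantee for the retained weight does not give one for the lost weight.

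As in [14], take a variable for each admissible subtree and a capacity constraint for each vertex. Here there is one variable for every pair of a color and a nonempty subtree, and every color also has capacity 1. A formulation of this kind was used for computation in [7]. The dual constraints are
$$z_c+\sum_{v\in S}y_v\ge w_c(S)\quad\text{for all colors }c\text{ and nonempty subtrees }S,\qquad y,z\ge0.\tag{10}$$
Sum (10) over the nonempty subtrees of any solution. This shows that the solution costs at least
$$D=\sum_c(W_c-z_c)-\sum_vy_v .$$

> **Procedure Recolor.** Root $T$ anywhere, and set $z_c=W_c/3$ for every color.
>
> 1. From the leaves upwards, compute
> $$d(v,c)=w_c(\{v\})+\sum_{u\text{ child of }v}\bigl(d(u,c)-y_u\bigr)^+,\qquad y_v=\max_c\bigl(d(v,c)-z_c\bigr)^+ .$$
> 2. From the root downwards, consider each vertex $v$ that has $y_v>0$ and is not yet in a *piece*. Choose a color $c$ attaining $y_v$. Grow a piece of color $c$ from $v$ by repeatedly adding the children $u$ with $d(u,c)>y_u$.
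> 3. For each color, let $S_c$ be a piece of that color with maximum $w_c$, or the empty set if there is none.

**Theorem 10.** *Recolor is a $3/2$-approximation algorithm for weighted convex recoloring of trees. It uses $O(Nm)$ arithmetic operations.*

*Proof.* By induction, $d(v,c)$ is the maximum of $w_c(S)-y(S\setminus\{v\})$ over the subtrees $S$ with top vertex $v$. Hence (10) holds. Step 2 grows a subtree that attains this maximum, so every piece $S$ of color $c$ satisfies $w_c(S)-z_c=y(S)$.

The pieces are disjoint, since a piece started earlier could reach a descendant of $v$ only through $v$. They cover all vertices with $y_v>0$.

Suppose that color $c$ has $n_c$ pieces, and that their $w_c$-values add up to $a_c\le W_c$. Then $\sum_vy_v=\sum_c(a_c-n_cW_c/3)$, so
$$\tfrac32D=\sum_c\Bigl(W_c-\tfrac32a_c+\tfrac12n_cW_c\Bigr).$$
The cost of the output is $\sum_c(W_c-w_c(S_c))$. It therefore suffices to show that
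$$\tfrac32a_c-w_c(S_c)\le\tfrac12n_cW_c .$$

- For $n_c=0$, both sides vanish.
- For $n_c=1$, the left side equals $a_c/2$.
- For $n_c=2$, we have $w_c(S_c)\ge a_c/2$, so the left side is at most $a_c$.
- For $n_c\ge3$, the left side is at most $\frac32W_c$.

Thus the cost is at most $\frac32D$. Step 1 takes $O(Nm)$ operations, which dominates the other steps. $\square$

## A The running time

**Lemma 11.** *The Two-Price Algorithm can be implemented deterministically in polynomial time, with the bounds of Propositions 6 and 8 holding for the actual outputs.*

*Proof.* There are at most $n$ levels and $O(n^2)$ windows, and (1) is needed only at left endpoints. The linear program thus has size $n^{O(k)}$, which is polynomial because $k$ is an absolute constant. Make-Blocks is a sequence of scans.

The prices $\pi_B$ are computed in at most $n$ rounds. Each round multiplies a common denominator by an integer of polynomial bit length. The prices $\langle p_J\rangle$ are sums over at most $n$ pieces of step functions. So all numbers have polynomial length.

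In the reverse pass of Price-Blocks, the expected $r$-value added at a level is
$$\sum_j\int_0^\infty\Bigl(1-\prod_{B\in\mathcal F}\bigl(1-P_B(j,\theta)\bigr)\Bigr)d\theta,$$
where $P_B(j,\theta)$ is the probability that $B$ supplies an interval of $j$ with $r_I\ge\theta$. This can be evaluated exactly, also after some draws have been fixed. Fix the draws one block at a time without decreasing the conditional expectation. Every level then adds $r$-value at least $\sum_{B\in\mathcal F}\pi_B$, and the proof of Proposition 6 gives $w(S)\ge\Pi$.

In Price-Windows, label the members of $S_0$ by distinct nonzero vectors over $\mathbb F_2$ of length $\lceil\log_2(n+1)\rceil$. Their inner products with one uniformly random vector are pairwise independent fair bits. We try all $O(n)$ vectors and keep the best result. $\square$

## B Time windows

In weighted throughput maximization there are $n$ jobs and any number of machines. On each machine, a job has a release time, a deadline, a positive processing time and a weight, all given in binary. Listing every possible start time could take exponential time. The next lemma shows that polynomially many start times suffice.

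**Lemma 12.** *Fix an integer $b\ge2$. From any feasible schedule on one machine, we can delete jobs carrying at most a fraction $2/b$ of the weight, and reschedule the others feasibly, so that every start time has the form*
$$r+(\text{a sum of fewer than }4^b\text{ processing times})+a\,p/n .$$
*Here $r$ is a release time, $p$ is a processing time, and $a\in\{0,\dots,n^2+n\}$.*

*Proof.* Number the scheduled jobs in order, with start times $s_i$, release times $r_i$ and processing times $p_i$. Compare jobs by processing time, breaking ties by index.

Define two forests on the jobs. In the first, the parent of a job is the nearest larger job to its right. In the second, it is the nearest larger job to its left. Delete the jobs whose depth in either forest is congruent to $\sigma$ modulo $b$. For some $\sigma$, this removes at most a fraction $2/b$ of the weight.

In a range of consecutive indices, call a surviving job *large* if it is larger than every deleted job in that range. We claim that a range has fewer than $4^b$ large jobs.

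If a forest parent of a large job lies in the range, then it is large too. So a chain of parents within the range, starting from a large job, contains no deleted job and has fewer than $b$ members. Arrange the large jobs in a binary tree: the largest is the root, and the jobs to its left and to its right form the two subtrees, recursively. The ancestors of a job on its right form its parent chain in the first forest, within the range. Those on its left do the same in the second forest. The tree therefore has depth less than $2b$, which proves the claim.

For surviving jobs $h\le i$, consider the range $h,\dots,i-1$. Let $q$ be the largest processing time deleted in this range, or 0 if there is none. Let $e(h,i)$ be $r_h$ plus the processing times of the surviving jobs in the range.

If $q=0$, all jobs in the range are large, and we put $t(h,i)=e(h,i)$. Otherwise, let $t(h,i)$ be the unique number of the form
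$$r_h+(\text{the processing times of the large jobs})+a\,q/n,\qquad a\in\mathbb Z,$$
such that
$$(i-1)\,q/n\le t(h,i)-e(h,i)<i\,q/n .$$
The surviving jobs that are not large have processing time at most $q$, so $0\le a\le n^2+n$. In both cases $t(h,i)$ has the required form, and $t(h,i)\le e(h,i)+q\le s_i$.

For fixed $h$, the value $q$ is non-decreasing in $i$, and hence so is $t(h,i)-e(h,i)$. It follows that $t(h,i')\ge t(h,i)+p_i$ for surviving jobs $i'>i$.

Start each surviving job $i$ at $s'_i=\max_{h\le i}t(h,i)$, where $h$ ranges over surviving jobs. Then $r_i=t(i,i)\le s'_i\le s_i$, and $s'_{i'}\ge s'_i+p_i$ for $i'>i$. So the new schedule is feasible. $\square$

**Theorem 13.** *Weighted non-preemptive throughput maximization on any number of unrelated machines has a deterministic polynomial-time 1.9995-approximation algorithm.*

*Proof.* Apply Lemma 12 on every machine with $b=2/\varepsilon$. For each job and machine, list the feasible intervals whose start times have the form in the lemma. There are polynomially many. Place the time axes of the machines one after another to obtain an instance of WJISP.

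Compatible sets in this instance are feasible schedules, and the best one has at least $1-\varepsilon$ times the optimal weight. By Theorem 9, we find a schedule with at least $0.500127\,(1-\varepsilon)>0.500126>1/1.9995$ times the optimal weight. $\square$
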